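\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\setlist{itemsep=2pt,topsep=4pt}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\BB}{\mathbb B}
\newcommand{\eps}{\varepsilon}\newcommand{\T}{\mathsf T}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cK}{\mathcal K}\newcommand{\cX}{\mathcal X}
\newcommand{\fp}{\mathsf p}\newcommand{\fq}{\mathsf q}
\newcommand{\fb}{\mathsf b}\newcommand{\ff}{\mathsf f}
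\newcommand{\va}{\mathbf a}\newcommand{\vb}{\mathbf b}\newcommand{\vc}{\mathbf c}
\newcommand{\ve}{\mathbf e}\newcommand{\vo}{\mathbf o}\newcommand{\vs}{\mathbf s}
\newcommand{\vt}{\mathbf t}\newcommand{\vu}{\mathbf u}\newcommand{\vv}{\mathbf v}
\newcommand{\vw}{\mathbf w}\newcommand{\vx}{\mathbf x}\newcommand{\vy}{\mathbf y}
\newcommand{\vz}{\mathbf z}\newcommand{\vzero}{\mathbf 0}
\newcommand{\vpi}{\boldsymbol\pi}\newcommand{\vbeta}{\boldsymbol\beta}
\newcommand{\vpsi}{\boldsymbol\psi}\newcommand{\vdelta}{\boldsymbol\delta}
\newcommand{\vell}{\boldsymbol\ell}\newcommand{\vnu}{\boldsymbol\nu}
\DeclareMathOperator{\poly}{poly}
\title{Bounded Integer Programming in $2^{O(d\log^2 d)}N^{O(d)}$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider integer programs
$\min\{\vc^{\T}\vx:A\vx=\vb,\ \vell\le\vx\le\vu,\ \vx\in\Z^n\}$ with $d$
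equations, finite variable bounds, and matrix entries in $[-N,N]$. For every
$\eps>0$ we solve them deterministically in time
\[
 n+2^{O_\eps(d\log^2(2d))}\,N^{(2+\eps)d},
\]
up to a factor polynomial in $d$, $\log n$, and the bit length of the input
numbers. Chen, Mao, and Zhang recently made the exponent of $N$ linear in $d$
when $d$ is a constant. As a function of $d$, however, the best bound has
remained $2^{\widetilde O(d^2)}$, even for $0/1$ matrices. Our bound refutes
the ILP Hypothesis of Rohwedder and W\k{e}grzycki, and under the Exponential
Time Hypothesis its dependence on $d$ is optimal up to one factor $\log d$ in
the exponent. The $2$ in $2+\eps$ can be replaced by any exponent $\rho\ge1$
achievable for $(\min,+)$-convolution, and by $1$ for feasibility. The
previous transfer from convolution stopped at $\rho=3/2$.
\end{abstract}

\section*{AI Statement}
This paper was produced by an AI system. Its proofs have been neither refereed
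nor machine-checked.

\tableofcontents

%======================================================================
\section{Introduction}\label{sec:intro}

Our subject is the integer program
\begin{equation}\label{eq:main}
 \min\{\vc^{\T}\vx:\ A\vx=\vb,\ \vell\le\vx\le\vu,\ \vx\in\Z^n\}
\end{equation}
with integer data, a $d\times n$ matrix $A$, and finite bounds written in
binary. Let $N=\max\{2,\max_{i,j}|A_{ij}|\}$. Let $\cB$ be the sum of $d$,
$\log n$, and the largest bit length of an input number; logarithms are to
base two. The task is to output an optimal vector, or to report that there is
no feasible one. We ask how the running time depends on $d$ and $N$ when
\emph{neither} is a constant.

\subsection{Previous work}

\paragraph{No upper bounds.}
For nonnegative variables, Papadimitriou's dynamic
program~\cite{Pap81} was improved by Eisenbrand and Weismantel~\cite{EW20} and
by Jansen and Rohwedder~\cite{JR23}, whose running time has leading term
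$O(\sqrt d\,N)^{2d}$. Knop, Pilipczuk, and Wrochna~\cite{KPW20} showed that
time $2^{o(d\log d)}$ times a polynomial is impossible under the Exponential
Time Hypothesis (ETH), already for feasibility with $0/1$ matrices. This lower
bound applies to \eqref{eq:main} as well.

\paragraph{Upper bounds and growing $d$.}
Eisenbrand and Weismantel~\cite{EW20} solve \eqref{eq:main} in time
$(dN)^{O(d^2)}$ times a polynomial. Rohwedder and
W\k{e}grzycki~\cite{RW24} formulated the \emph{ILP Hypothesis}: for $N=O(1)$
and every $\eps>0$, feasibility cannot be decided in time
$2^{O(d^{2-\eps})}\poly(n)$. They proved it equivalent to the corresponding
statements for Closest String over a binary alphabet, Discrepancy
Minimization, Set Multi-Cover, and Set Multi-Packing.

\paragraph{Upper bounds and fixed $d$.}
Chen, Mao, and Zhang decide feasibility in time
$O_{d,\eps}(n+N^{d+\eps})$~\cite{CMZ26a}. In~\cite{CMZ26b} they solve
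\eqref{eq:main} with one linear program and
$O_d(n)+O_{d,\eps}(N^{2d+\eps}\log^2(\|\vc\|_\infty+2))$ further operations.
After Alman and Vassilevska Williams refuted the $(\min,+)$-convolution
hypothesis~\cite{AVW26}, Zhou~\cite{Zhou26} gave a truly subquadratic
algorithm for bounded knapsack. Chen, Mao, and Zhang~\cite{CMZ26c} then showed
that a convolution algorithm of exponent $\rho$ solves \eqref{eq:main} with
one linear program and additional time
\begin{equation}\label{eq:previous}
 \widetilde O_{d,\eps}\bigl(n+N^{(\max\{\rho,3/2\}+\eps)d}\bigr)\poly_{d,\eps}(\cB).
\end{equation}
These theorems leave the dependence on $d$ unspecified, so they do not improve
on~\cite{EW20} when $N$ is small.

\subsection{Our results}

Call $\rho\in[1,2]$ \emph{admissible} if the $(\min,+)$-convolution of two
arrays of length $m$, whose entries are $k$-bit integers or $+\infty$, can be
computed in time $m^\rho\poly(k+\log m)$. The naive algorithm makes $\rho=2$
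admissible. The values $\rho=1.99985$ (deterministic) and $\rho=1.96014$
(randomized) are also admissible; see \cite[Section~1]{CMZ26c} and
\cite[Lemma~3.6]{Zhou26}.

\begin{theorem}[Bounded integer programming]\label{thm:main}
Let $\rho$ be admissible and $0<\eps\le1$. Problem \eqref{eq:main} can be
solved in time
\begin{equation}\label{eq:time}
 \Bigl(n+2^{O(\eps^{-2}d\log^2(2d/\eps))}\,N^{(\rho+\eps)d}\Bigr)\poly(\cB),
\end{equation}
where the implied constant and the polynomial are independent of $d$, $N$, and
$\eps$. The algorithm is deterministic if the convolution algorithm is, and
otherwise has bounded error. For $\vc=\vzero$ the bound holds
deterministically with $\rho=1$. The $d$ rows may also be inequalities or
two-sided constraints.
\end{theorem}

\begin{corollary}[Small coefficients]\label{cor:small}
For $N=O(1)$, problem \eqref{eq:main} can be solved deterministically in time
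$2^{O(d\log^2d)}$ times a polynomial in the input length. In particular, the
ILP Hypothesis is false. The same bound holds for Closest String with $d$
binary strings, for Discrepancy Minimization with $d$ sets, and for Set
Multi-Cover and Set Multi-Packing on a universe of size $d$.
\end{corollary}

\begin{proof}
Take $\rho=2$ and $\eps=1$. The decision versions of the four problems are
instances of \eqref{eq:main} with $O(d)$ rows and $N=2$
\cite[Section~2]{RW24}.
\end{proof}

The theorem also strengthens the known bounds for fixed $d$. It removes the
floor $3/2$ in \eqref{eq:previous} and makes the degree of the polynomial
independent of $d$ and $\eps$. Moreover, $\eps$ need not be constant. With
$\eps=(\log N)^{-1/3}$ the second term of \eqref{eq:time} becomes
$N^{\rho d}\,2^{O(d(\log N)^{2/3}\log^2(2d\log N))}$, which is
$N^{\rho d+o(1)}$ for fixed $d$. Two limitations remain. A factor $\log d$
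separates our exponent from the ETH lower bound. Also, like~\cite{CMZ26c}, we
allow a polynomial in $\cB$ where \cite{CMZ26b} has the sharper factor
$\log^2(\|\vc\|_\infty+2)$.

The proof consists of three steps.
\begin{enumerate}
\item \emph{A test with polynomial losses}
(Sections~\ref{sec:value}--\ref{sec:test}). Given a target and a cost level,
the test either guarantees cheap integer solutions near the target or exhibits
an obstruction.
\item \emph{Almost lossless branching}
(Sections~\ref{sec:packing}--\ref{sec:children}). Targets are grouped into
clusters that share an obstruction, and each cluster yields one smaller
problem.
\item \emph{Accounting} (Sections~\ref{sec:impl}--\ref{sec:recursion}). The
whole recursion has about $N^d$ table entries, and its only superlinear
operation is convolution.
\end{enumerate}

\paragraph{Our approach.}
We build on the recursion of~\cite{CMZ26b}. From that paper we take the three
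kinds of children, the body of affordable displacements with its comparison
and deviation bounds, the use of a reserve to repair rounding errors, the
conversion of a thin fibre into a new coordinate, the ordering of anchors by
cost allowance, and the accounting by buffered mass and normalized volume.
Convolution tables for removed items appear in~\cite{Zhou26,CMZ26c}. We prove
all the versions we need and use no theorem from these papers, apart from the
admissible values of $\rho$ quoted above.

Three ingredients are new in this setting. The reserve is built from
dissociated sets, so no inverse theorem is needed. Clusters are formed by
region growing, which loses a factor close to one where a packing argument
loses an exponential factor. Finally, the threshold for removing items is
placed at a gap in a spectrum, so that the loss is exponential only in the
number of directions that make progress.

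\subsection{Further related work}

\paragraph{Subset sum.}
Jin and Mao~\cite{JM26} and, independently, \cite{CMZ26a} solve subset sum in
time $O(n+N^{1+o(1)})$. Both use Macbeath regions and the inverse theorem of
Conlon, Fox, and Pham~\cite{CFP23}. Our tables for removed items use
Bringmann's colour coding~\cite{Bri17}, derandomized by hashing modulo primes
as in~\cite{FKS84}.

\paragraph{Origins of the tools.}
That a maximal dissociated set is small and spans with coefficients $0,\pm1$
is a standard fact of additive combinatorics~\cite{TV06}. The same pigeonhole
argument underlies the support bound of Eisenbrand and Shmonin~\cite{ES06}.
Fischer, Polak, and Schmidt~\cite{FPS26} replace Freiman's theorem by a weaker
covering statement in a similar spirit, for a different problem. Region
growing comes from graph decomposition~\cite{Awe85,LR99}.

%======================================================================
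\section{Technical overview}\label{sec:overview}

Let $L\approx d\log(dN)$. The recursion has depth at most $L$, so a loss of
$2^{\Theta(d)}$ per level would bring back a quadratic exponent. We can afford
$\poly(L)^d$ once, and we can afford $\poly(L)$ for each unit of progress.

\subsection{Background: round, or reduce}

Near a target there is a symmetric convex body $Q$ of displacements that
fractional solutions can realize at small extra cost. If $Q$ is large compared
with the columns, we try to round a fractional solution and repair the error
with a few reserved items. This can fail in three ways. The body $Q$ may be
thin. The cheap columns may generate a proper sublattice. Or some integer
functional of the variables, not implied by the equations, may be almost
constant on all cheap solutions.

We raise the cost level until rounding first succeeds. Success bounds the cost
of the optimum, so the obstruction found at the previous level applies to the
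optimum. It identifies variables that differ from known values by only a few
units in total. We remove those variables by convolution and recurse. No
search over the optimal value is needed.

\subsection{A reserve from dissociated sets}

A set of vectors is \emph{dissociated} if its subset sums are distinct. A
maximal dissociated set of columns has $\poly(L)$ elements, and every column
is a $\{0,\pm1\}$-combination of them. Set aside many disjoint sets of this
kind, and then choose one more, $G$, among the remaining columns. Each column
of $G$ now has many disjoint representations in the reserve. For instance, a
reserve containing $2,3,6,11$ can supply the weight $5$ twice: once by adding
$2$ and $3$, and once by exchanging $6$ for $11$.

So the reserve fills a large box in the coordinates given by $G$. These
coordinates are highly redundant, but there are only $\poly(L)$ of them, and
the flatness theorem loses only a polynomial in the dimension. Making flatness
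constructive takes time exponential in $|G|$. We can afford this because
dissociativity bounds $2^{|G|}$ by the size of a table that we build anyway.

\subsection{Why the losses do not accumulate}

We measure a set of targets by the size of a neighbourhood of it, its
\emph{mass}. A cluster is grown until one more layer would increase its mass
by a factor of at most $1+1/L$. Over all levels, clustering then costs a
constant factor.

Removing variables makes the residual target uncertain. Where $Q$ is wide, the
neighbourhood absorbs this uncertainty. Each other direction costs a factor
$\poly(L)$, and only the very thin ones also shrink the remaining columns.
Among $O(\log L)$ removal thresholds there is always one for which at least
half of the costly directions are very thin. With that threshold, the progress
pays for the loss.

%======================================================================
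\section{Finite bounds and convex types}\label{sec:types}

An inequality or two-sided row becomes an equation with one slack variable,
whose bounds are finite because the row is bounded on the box. We reject if
some interval $[\ell_i,u_i]$ is empty, and set each variable with a zero
column to a cheapest endpoint. Put
\[
 \Omega=1+\sum_{i=1}^n(1+|c_i|)(1+|\ell_i|+|u_i|).
\]
Variables with the same column form a \emph{type}. From now on $i$ indexes
types and $\va_i$ is the column of type $i$. Let $F_i(\xi)$ be the least cost
of an assignment to the variables of type $i$ with sum $\xi$. Filling the
variables in order of cost shows that $F_i$ is convex and piecewise linear on
an interval, with integer breakpoints. At an integer $\xi$ its value is
attained by an integer assignment. Extend $F_i$ to $\R$ with slope $-\Omega$
on the left and $\Omega$ on the right, and write $F(\vx)=\sum_iF_i(x_i)$.

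\begin{lemma}[Removing the bounds]\label{lem:penalty}
If \eqref{eq:main} is feasible, the integer minimizers $\vz$ of $F$ subject to
$\sum_iz_i\va_i=\vb$ are exactly the optimal solutions of \eqref{eq:main},
summed within each type. They satisfy $\|\vz\|_1\le\Omega$.
\end{lemma}

\begin{proof}
The objective varies by less than $\Omega$ over the original box. An integer
vector outside the original intervals costs at least $\Omega$ more than its
projection onto them, and hence more than every feasible solution.
\end{proof}

Sorting and forming prefix sums takes time $n\poly(\cB)$. Afterwards binary
search evaluates $F_i$, or minimizes $F_i$ plus a linear function over an
interval. For the analysis we fix one minimizer $\vz$ whenever \eqref{eq:main}
is feasible.

%======================================================================
\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

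For a set $X$ of types we write $A_X\vx=\sum_{i\in X}x_i\va_i$ and
$F_X(\vx)=\sum_{i\in X}F_i(x_i)$. We omit the subscript when $X$ is the
current pool. Prices and functionals are row vectors. A \emph{form} is a
rational positive semidefinite quadratic form $\ff$. We put
$\|\vw\|_\ff=\ff(\vw)^{1/2}$, and $\ff\preceq\ff'$ means that $\ff\le\ff'$
everywhere. For a positive definite form on a lattice, $\BB_\ff(\theta)$ is
the set of \emph{lattice} points of norm at most $\theta$. Its
\emph{normalized volume} is $\Psi(\ff)=(\det\ff)^{-1/2}$, with the determinant
taken in a lattice basis; in rank zero it is $1$.

\subsection{Global parameters}

Let $L$ be the least power of two with $L\ge\max\{2^{10},\,d\log(4dN)\}$. Let
$s\ge14$ be an integer, which will be of order $1/\eps$. Set
\begin{equation}\label{eq:params}
\begin{gathered}
 R=L^s,\qquad Z=L^{s^2\log L},\qquad W=L^{23},\qquad B=L^{24}Z,\\
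 E=4L^4B=4L^{28}Z,\qquad K=L^{38}Z,\qquad H=KR^{3\log L+3}.
\end{gathered}
\end{equation}
Here $R$ and $Z$ are the volume gains from a thin direction and from a new
coordinate, and $W$ is a flatness constant. The reserve has at most $E$ units
and fills a box of radius $2B$. The number $K$ is the threshold for thinness,
and $H$ is the scale of the buffers. Define $\Xi$ by
\begin{equation}\label{eq:Xi}
 \log\Xi=ds^2\log^2L+L/s .
\end{equation}
All parameters in \eqref{eq:params} are $\Xi^{O(1)}$. The notation
$O^*(\cdot)$ hides a factor $\Xi^{O(1)}\poly(\cB)$. A rational number is
\emph{short} if it has $\poly(\cB+\log H)$ bits.

\subsection{Nodes}\label{sec:nodes}

A \emph{node} of depth $j\in\{0,\dots,L\}$ consists of a pool $I$ of types
with current columns $\va_i\in\Z^r$, a finite nonempty set $Y\subseteq\Z^r$ of
targets, a positive definite form $\fp$, a form $\fq$, and a reference
$\vy\in\mathbb Q^I$. The functions $F_i$ never change. With $\Psi=\Psi(\fp)$
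we maintain the following invariants.
\begin{enumerate}[label=(I\arabic*)]
\item\label{I:cols} The columns are distinct, nonzero, and generate $\Z^r$.
One linear map sends them to the original columns.
\item\label{I:norm} $\fp(\va_i)\le\frac12+\frac j{2L}$ for $i\in I$, and
$\|\vt\|_\fp\le\Omega$ for $\vt\in Y$.
\item\label{I:pot} $j+r+\log\Psi\le L$ and $r\le d+(L-\log\Psi)/\log Z$.
\item\label{I:q} $\fq\preceq jL^{16}K^{-2}\fp$.
\end{enumerate}
The form $\fp$ bounds the columns, while $\fq$ records what is known about
$\vz$. The node is \emph{faithful} if
\begin{equation}\label{eq:faithful}
 A_I\vz\in Y\qquad\text{and}\qquad
 \sum_{i\in I}|z_i-y_i|\,\|\va_i\|_\fq\le jL^{12}.
\end{equation}
By \ref{I:cols} and Lemma~\ref{lem:penalty}, at every node the restriction of
$\vz$ to $I$ minimizes $F_I$ over the integer vectors with target $A_I\vz$.

The root contains all types and uses the lattice they generate. It has
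$Y=\{\vb\}$, $\fp=\|\cdot\|_2^2/(2dN^2)$, $\fq=0$, and $\vy=\vzero$. If $\vb$
lies outside this lattice or $\|\vb\|_\fp>\Omega$, we report infeasibility. A
sublattice of $\Z^d$ has covolume at least one, so $\Psi\le(2dN)^d$. Thus the
root satisfies the invariants, and it is faithful if \eqref{eq:main} is
feasible.

\begin{lemma}[Lattice balls]\label{lem:balls}
Let $\ff$ be a positive definite form on $\Z^r$, where $1\le r\le L$. Suppose
that $r$ independent integer vectors of norm at most one are given, and let
$\theta\ge1$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $|\det(\vw_1,\dots,\vw_r)|\le\Psi(\ff)\prod_l\|\vw_l\|_\ff$ for all
vectors $\vw_l$. In particular $\Psi(\ff)\ge1$.
\item $|\BB_\ff(1)|\ge L^{-r}\Psi(\ff)$. The set $\BB_\ff(\theta)$ can be
listed by testing at most $(3\theta)^r\Psi(\ff)$ candidates.
\item The convolution of two tables supported on translates of
$\BB_\ff(\theta)$ reduces to one convolution of arrays of length at most
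$(12\theta)^r\Psi(\ff)$.
\item Restricting $\ff$ to a sublattice does not increase $\Psi(\ff)$. For a
proper sublattice of rank $r$ it at least halves $\Psi(\ff)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) is Hadamard's inequality, and holds for every $r$.

(b) The real ball of radius $1/2$ has volume at least $r^{-r/2}\Psi(\ff)$, so
some translate contains that many integer points. Subtracting one of them maps
them into $\BB_\ff(1)$. For the listing, use the Hermite normal form to obtain
a basis of $\Z^r$ spanning the same flag as the given vectors. Its
Gram--Schmidt lengths $\gamma_l$ are at most one and have product
$1/\Psi(\ff)$. Choose the coordinates from last to first. There are at most
$2\theta/\gamma_l+1\le3\theta/\gamma_l$ choices for coordinate $l$.

(c) Take integers $m_l\in(4\theta/\gamma_l,6\theta/\gamma_l]$ and reduce
coordinate $l$ modulo $m_l$. A nonzero vector in the kernel has norm greater
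than $4\theta$, as its last nonzero coordinate shows. So the reduction is
injective on $\BB_\ff(2\theta)$. Writing the residues in the mixed radix
$(2m_l)_l$ avoids carries.

(d) Extend a basis of the sublattice to rank $r$ by some of the given vectors.
This does not increase the covolume, and the result is a sublattice of $\Z^r$
of full rank. A proper sublattice of full rank has index at least two.
\end{proof}

Consequently, every node with $r\ge1$ satisfies
\begin{equation}\label{eq:nodefacts}
 j<L,\qquad r\le L,\qquad 1\le\Psi\le2^L,\qquad L^r\le\Xi,\qquad |I|\le3^r\Psi .
\end{equation}

\subsection{Classical primitives}

We use two results from the literature.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P:gls} For a rational polyhedron $\cK\subseteq\R^k$ with a known
bound on its vertex or facet complexity, linear optimization and separation
reduce to each other in oracle-polynomial time. Either oracle yields optimal
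primal and dual solutions, and a decomposition of a given point into vertices
and rays if $\cK$ is pointed \cite[Chapter~6]{GLS88}. If $\cK$ is a
full-dimensional polytope, it also yields a point $\vo$ and a centred
ellipsoid $\cE$ with $\vo+\cE\subseteq\cK\subseteq\vo+2k^{3/2}\cE$
\cite[Theorem~4.6.1]{GLS88}. If $\cK=-\cK$, one may take $\vo=\vzero$.
\item\label{P:slide} In a lattice of rank $3m$, with $m\ge2$, slide
reduction~\cite{GN08} finds a nonzero vector of length at most
$(2m)^4\lambda_1$, where $\lambda_1$ is the minimum length. It takes
polynomial time plus polynomially many exact shortest vector computations in
rank at most $m$. Each of these takes deterministic time $2^{2m+o(m)}$ times a
polynomial~\cite{MV13}.
\end{enumerate}
They give a version of Lenstra's dichotomy~\cite{Len83} with polynomial width.
The argument by Korkine--Zolotarev bases follows~\cite{LLS90}.

\begin{lemma}[Point or thin direction]\label{lem:flat}
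Let $\cK\subseteq\R^k$, where $1\le k\le L^2$, be a polytope given with short
$\vo$ and $\cE$ as in \ref{P:gls}. In time $O^*(2^k)$ one can do one of the
following.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Certify that every translate of $\frac12\cK$ contains an integer point.
Such a point can then be found in polynomial time.
\item Find a nonzero $\vpsi\in\Z^k$ with
$\max_\cK\vpsi-\min_\cK\vpsi\le W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the norm with unit ball $\cE$. A lattice of rank at most $k$ can be padded
with long orthogonal vectors to rank $3m$, where $m=\lfloor k/3\rfloor+2$. So
\ref{P:slide} approximates its shortest vector within $(2m)^4\le L^8$ in time
$O^*(2^k)$. Build a basis of $\Z^k$ as follows. Let $\Lambda_l$ be the
projection of $\Z^k$ orthogonal to the first $l-1$ basis vectors. The $l$th
basis vector is a size-reduced lift of a primitive, approximately shortest
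vector of $\Lambda_l$.

If all Gram--Schmidt lengths are at most $1/L$, the nearest plane
algorithm~\cite{Bab86} finds an integer point within distance
$\sqrt k/(2L)\le1/2$ of any given point. This gives (i). Otherwise
$\lambda_1(\Lambda_l)\ge L^{-9}$ for some $l$. Minkowski's theorem gives
$\lambda_1(\Lambda_l)\lambda_1(\Lambda_l^*)\le k$, and $\Lambda_l^*$ is
contained in the dual of $\Z^k$. That dual therefore has a nonzero vector of
length at most $L^{11}$, and we find one of length at most $L^{19}$. Its width
on $\cK$ is at most $4L^3\cdot L^{19}\le W$.
\end{proof}

%======================================================================
\section{Value functions and deviations}\label{sec:value}

In Sections~\ref{sec:value}--\ref{sec:impl} we fix a node with $r\ge1$. Since
$F$ is coercive, $f(\vt)=\min\{F(\vx):A\vx=\vt,\ \vx\in\R^I\}$ is a finite,
coercive, piecewise linear convex function on $\R^r$. For each target $\vt$ we
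fix a minimizer $\vx^*$ and a price $\vpi$ such that $\vpi\va_i$ is a
subgradient of $F_i$ at $x_i^*$ for all $i$. The \emph{reduced costs} at $\vt$
are
\[
 \bar F_i(\xi)=F_i(\xi)-F_i(x^*_i)-\vpi\va_i(\xi-x_i^*)\ \ge0,
 \qquad \bar F(\vx)=\sum_i\bar F_i(x_i).
\]
If $A\vx=\vt+\vw$, then
\begin{equation}\label{eq:reduced}
 \bar F(\vx)=F(\vx)-f(\vt)-\vpi\vw .
\end{equation}
The least reduced cost at $\vt+\vw$ is therefore the convex function
$V(\vw)=f(\vt+\vw)-f(\vt)-\vpi\vw\ge0$. For a \emph{level} $g>0$ put
\[
 Q(\vt,g)=\{\vw:f(\vt+\vw)+f(\vt-\vw)-2f(\vt)\le2g\}
 =\{\vw:V(\vw)+V(-\vw)\le2g\}.
\]
This is a full-dimensional symmetric polytope, and $\|\cdot\|_{\vt,g}$ denotes
its gauge. By convexity, $V\le2\theta g$ on $\theta Q(\vt,g)$ for
$0\le\theta\le1$, and
\begin{equation}\label{eq:dilate}
 Q(\vt,g)\subseteq Q(\vt,\theta g)\subseteq\theta Q(\vt,g)\qquad(\theta\ge1).
\end{equation}
The next two lemmas are variants of lemmas in~\cite{CMZ26b}.

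\begin{lemma}[Comparison]\label{lem:compare}
If $\vs\in\frac12Q(\vt,g)$, then
$\frac14Q(\vt,g)\subseteq Q(\vt+\vs,g)\subseteq4Q(\vt,g)$.
\end{lemma}

\begin{proof}
We have $Q(\vt+\vs,g)=\{\vw:V(\vs+\vw)+V(\vs-\vw)-2V(\vs)\le2g\}$ and
$0\le V(\pm\vs)\le g$. If $\vw\in\frac12Q(\vt,g)$, then $V(\vs\pm\vw)\le2g$.
Hence $\vw\in Q(\vt+\vs,2g)\subseteq2Q(\vt+\vs,g)$. Conversely, if
$\vw\in Q(\vt+\vs,g)$, then $V(\vs+\vw)+V(\vs-\vw)\le4g$. Averaging both
points with $-\vs$ gives $V(\vw/2)+V(-\vw/2)\le3g$, so $\vw/2\in2Q(\vt,g)$.
\end{proof}

\begin{lemma}[Deviations]\label{lem:deviation}
Suppose that $A\vx\in\vt+Q(\vt,g)$ and $\bar F(\vx)\le5g$. If a form $\ff$
satisfies $\|\cdot\|_\ff\le C\|\cdot\|_{\vt,g}$, then
$\sum_i|x_i-x_i^*|\,\|\va_i\|_\ff\le7rC$.
\end{lemma}

\begin{proof}
Write $A\vx=\vt+\vs$, and let $|\delta_i|\le|x_i-x_i^*|$ for all $i$. The two
vectors $(\vx+\vx^*\pm\vdelta)/2$ lie coordinatewise between $\vx$ and
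$\vx^*$, and they sum to $\vx+\vx^*$. By convexity of each $\bar F_i$, their
reduced costs sum to at most $5g$. Their targets are
$\vt+(\vs\pm A\vdelta)/2$. Since $V(-\vs/2)\le g$, averaging with $-\vs/2$
gives $V(A\vdelta/4)+V(-A\vdelta/4)\le\frac72g$. Hence
$\|A\vdelta\|_{\vt,g}\le7$ by \eqref{eq:dilate}.

Write $\ff=\sum_{l\le r}\xi_l^2$ with linear functionals $\xi_l$. Choosing the
signs in $\vdelta$ according to $\xi_l$ gives
$\sum_i|x_i-x_i^*|\,|\xi_l(\va_i)|\le7C$. Now sum over $l$.
\end{proof}

%======================================================================
\section{Testing a target: a cheap solution or an obstruction}\label{sec:test}

Fix $\vt\in Y$ and a level $g$, and write $Q=Q(\vt,g)$. The test has four
possible outcomes: \emph{thin}, \emph{arithmetic}, \emph{lift}, and
\emph{pass}.

\subsection{Step 1: depth}

By \ref{P:gls}, compute a form $\fq_{\vt,g}$ with
\begin{equation}\label{eq:round}
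 \|\cdot\|_{\vt,g}\le\|\cdot\|_{\fq_{\vt,g}}\le L^2\|\cdot\|_{\vt,g}.
\end{equation}
If $K^2\fq_{\vt,g}\not\preceq\fp$, stop with outcome \emph{thin}. Otherwise
\begin{equation}\label{eq:deep}
 \|\vw\|_{\vt,g}\le\|\vw\|_\fp/K,\qquad\text{and so}\qquad
 \|A\vdelta\|_{\vt,g}\le\|\vdelta\|_1/K\quad(\vdelta\in\R^I).
\end{equation}

\subsection{Step 2: a dissociated reserve}

\begin{lemma}[Spanning sets]\label{lem:span}
Every $I_0\subseteq I$ has a subset $S$ such that each column of $I_0$ is a
$\{0,\pm1\}$-combination of the columns of $S$, with $|S|\le L^2$ and
$2^{|S|}\le(3L^2)^r\Psi$. The set and the combinations can be found in time
$O^*(\Psi)$.
\end{lemma}

\begin{proof}
Scan $I_0$, adding a type to $S$ whenever its column is not yet such a
combination. The subset sums of $S$ remain distinct, since a relation would
express its most recently added column by earlier ones. As long as
$|S|\le L^2$, all combinations lie in $\BB_\fp(L^2)$. Then
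Lemma~\ref{lem:balls}(b) and \eqref{eq:nodefacts} give
$2^{|S|}\le(3L^2)^r\Psi\le(6L^2)^L<2^{L^2}$, so $|S|$ never reaches $L^2$. To
implement the scan, store the values of all combinations with one
representation each, and update this table after each addition.
\end{proof}

Let $J_i$ be the union of $\{x_i^*\}$ and all intervals $[k,k+1]$, $k\in\Z$,
on which the slope of $\bar F_i$ is at most $g/E$ in absolute value. By
convexity, $J_i$ is an interval with integer or infinite endpoints. Its length
is the \emph{capacity} of type $i$.

Perform $4L^2B$ rounds. In each round, apply Lemma~\ref{lem:span} to the types
of positive remaining capacity, and take one unit of capacity from every type
of the resulting set. Let $n_i$ be the number of units taken from type $i$.
These units form the \emph{reserve}, and $\sum_in_i\le E$.

Lower the right endpoint of each $J_i$ by $n_i$, and let $\cX\subseteq\R^I$ be
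the product of the shortened intervals. Let $I'$ be the set of types whose
capacity is still positive, and let $X=I\setminus I'$. For $i\in X$ the
shortened interval is a single integer $e_i$. If the columns of $I'$ do not
generate $\Z^r$, stop with outcome \emph{arithmetic}.

Otherwise apply Lemma~\ref{lem:span} to $I'$. The columns of the resulting set
form an $r\times D$ matrix $G$ with $G\Z^D=\Z^r$. Every $i\in I'$ receives a
vector $\vu_i\in\{0,\pm1\}^D$ with $G\vu_i=\va_i$, and the columns of $G$
receive the unit vectors. Define
\[
 U\vx=\sum_{i\in I'}x_i\vu_i,\qquad \phi(\vu)=A_X\ve+G\vu,\qquad
 \cC_0=\{U\vx:\vx\in\cX,\ \bar F(\vx)\le3g\}.
\]
Then $A\vx=\phi(U\vx)$ for $\vx\in\cX$. For $\vx\in\R^I$, let $\vx^\circ$ be
the nearest point of the box $\cX$.

\begin{lemma}[Reserve and remaining depth]\label{lem:reserve}
Part \textup{(a)} holds whenever Step~2 is reached, and \textup{(b)} and
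\textup{(c)} hold whenever it is completed.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\|\vx-\vx^\circ\|_1\le(\bar F(\vx)/g+1)E$ and
$\bar F(\vx^\circ)\le\bar F(\vx)+g$.
\item $\vt+\frac12Q\subseteq\phi(\cC_0)$.
\item There is $\vt_0\in\Z^r$ with $\|\vt_0\|_\fp\le E$ such that, for every
integer $\vw\in[-2B,2B]^D$, one can find integers $0\le\nu_i\le n_i$ with
$A\vnu=\vt_0+G\vw$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) First move each $x_i$ into $J_i$. Every unit of this movement lowers the
reduced cost by more than $g/E$. Then move into the shortened intervals. This
takes at most $E$ units in total, each costing at most $g/E$.

(b) Every point of $\vt+Q$ equals $A\vx$ for some $\vx$ with
$\bar F(\vx)\le2g$. By (a), $U\vx^\circ\in\cC_0$. By \eqref{eq:deep},
$\|A\vx-A\vx^\circ\|_{\vt,g}\le3E/K\le\frac12$. Hence
$\vt+Q\subseteq\phi(\cC_0)+\frac12Q$. The set $\phi(\cC_0)$ is a polyhedron
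and $Q$ is compact, so $\frac12Q$ cancels when we compare support functions.

(c) Assign $4B$ rounds to each column of $G$, using no round twice. Column $l$
had positive capacity in each of its rounds. It therefore equals the sum of a
set $S^+$ minus the sum of a set $S^-$, where $S^+$ and $S^-$ consist of units
taken in that round. Select $S^+$ in the first $2B+w_l$ of these rounds and
$S^-$ in the others. The total is $\vt_0+G\vw$, where $\vt_0$ is the total for
$\vw=\vzero$.
\end{proof}

\subsection{Step 3: the fibre}

Put
\[
 \cC=\cC_0+[-B,B]^D,\qquad \cK=\cC\cap\phi^{-1}(\vt).
\]
By Lemma~\ref{lem:reserve}(b), $\cK$ has full dimension $D-r$ in
$\phi^{-1}(\vt)$. It is also bounded. Indeed, if $U\vx+\vw\in\cK$, then
$A\vx=\vt-G\vw$ is bounded, so \eqref{eq:reduced} bounds $F(\vx)$, and $F$ is
coercive. Since $G\Z^D=\Z^r$, the integer points over any integer target form
a coset of $\ker G\cap\Z^D$.

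If $D=r$, the outcome is \emph{pass}. Otherwise apply Lemma~\ref{lem:flat} to
$\cK$, in a basis of $\ker G\cap\Z^D$. In case (i) the outcome is \emph{pass},
and in case (ii) it is \emph{lift}. In the latter case we extend the
functional to an integer functional $\vpsi$ on $\Z^D$. This is possible
because $\ker G\cap\Z^D$ is a direct summand of $\Z^D$.

\begin{lemma}[Success]\label{lem:pass}
If the outcome is pass, then for every integer $\vt'\in\vt+\frac18Q$ one can
find $\vx\in\Z^I$ with $A\vx=\vt'$ and $\bar F(\vx)\le5g$.
\end{lemma}

\begin{proof}
By \eqref{eq:deep}, the point $\vt''=\vt'-\vt_0$ lies in $\vt+\frac14Q$.
Lemma~\ref{lem:reserve}(b) gives $\vu'\in\cC$ with $\phi(\vu')=2\vt''-\vt$.
The fibre of $\cC$ over $\vt''$ contains $\frac12\cK+\frac12\vu'$, and hence
an integer point $\vu$. Write $\vu=U\vx'+\vw'$ with $\vx'\in\cX$,
$\bar F(\vx')\le3g$, and $\|\vw'\|_\infty\le B$.

The function $\bar F$ is affine on the box
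$\prod_i[\lfloor x_i'\rfloor,\lceil x_i'\rceil]\subseteq\cX$. Minimize it
there with $U\vx'$ held fixed. An optimal vertex has at most $D$ fractional
coordinates. Rounding them down gives an integer $\vx''\in\cX$ with
$\bar F(\vx'')\le3g+Dg/E\le4g$. The integer vector $\vw=\vu-U\vx''$ satisfies
$\|\vw\|_\infty\le B+D\le2B$. Take $\vnu$ from Lemma~\ref{lem:reserve}(c) and
put $\vx=\vx''+\vnu$. Then $A\vx=\phi(\vu)+\vt_0=\vt'$. Every $x_i$ lies in
$J_i$, so adding $\vnu$ costs at most $g$.
\end{proof}

\begin{lemma}[Failure]\label{lem:fail}
Suppose that the outcome is arithmetic or lift. Call $\vx\in\R^I$
\emph{relevant} if $A\vx\in\vt+\frac14Q$ and $\bar F(\vx)\le10g$. Every
relevant $\vx$ satisfies $\sum_{i\in X}|x_i-e_i|\le11E$. If the outcome is
lift, one can compute $\vbeta\in\mathbb Q^r$ and $\lambda_0\in\mathbb Q$ with
\begin{align}
 |\vpsi\vu_i-\vbeta\va_i|&\le1/(LZ)&&\text{for all }i\in I',\label{eq:thickness}\\
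 |\vpsi U\vx-\vbeta A_{I'}\vx-\lambda_0|&\le L^{28}&&\text{for all relevant }\vx.\label{eq:strip}
\end{align}
\end{lemma}

\begin{proof}
For relevant $\vx$, Lemma~\ref{lem:reserve}(a) gives
$\|\vx-\vx^\circ\|_1\le11E$ and $\bar F(\vx^\circ)\le11g$. This proves the
first claim.

In the lift case, minimize $\vpsi$ over $\cK$. Linear programming duality
gives $\vbeta$ and $\lambda_0$ such that the affine function
$\lambda(\vu)=\vpsi\vu-\vbeta G\vu-\lambda_0$ is nonnegative on $\cC$ and has
minimum zero on $\cK$. As $G\vu$ is constant on $\cK$, we have $\lambda\le W$
there. Call $\vu\in\cC$ \emph{central} if $\phi(\vu)\in\vt+\frac12Q$. For
central $\vu$, Lemma~\ref{lem:reserve}(b) gives $\vu'\in\cC$ with
$(\vu+\vu')/2\in\cK$. Hence $0\le\lambda\le2W$ at every central point.

Let $\vx_0=(\vx^*)^\circ$, so that $\bar F(\vx_0)\le g$ and
$\|\vx_0-\vx^*\|_1\le E$. Since $(E+DB)/K\le\frac12$, all points of
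$U\vx_0+[-B,B]^D$ are central. Therefore
$\|\vpsi-\vbeta G\|_1\le W/B=1/(LZ)$, which gives \eqref{eq:thickness}.

Let $\vx$ be relevant. Since $11E/K\le\frac14$, we have
$A\vx^\circ\in\vt+\frac12Q$. The vector $\hat\vx=(\vx^\circ+4\vx_0)/5\in\cX$
has reduced cost at most $3g$, so $U\hat\vx$ is central. Thus
$|\lambda(U\vx^\circ)|=|5\lambda(U\hat\vx)-4\lambda(U\vx_0)|\le10W$. By
\eqref{eq:thickness}, replacing $\vx^\circ$ by $\vx$ changes the value by at
most $11E/(LZ)=44L^{27}$. This proves \eqref{eq:strip}.
\end{proof}

\subsection{The critical level}

\begin{lemma}[High levels pass]\label{lem:high}
The outcome is pass whenever $g\ge L^3K\Omega\Psi$.
\end{lemma}

\begin{proof}
By Cramer's rule and Lemma~\ref{lem:balls}(a), every $\vw$ is a combination of
$r$ independent columns with coefficients of absolute value at most
$\Psi\|\vw\|_\fp$. Each $F_i$ is $\Omega$-Lipschitz, so
$\|\vw\|_{\vt,g}\le L\Omega\Psi\|\vw\|_\fp/g$. By \eqref{eq:round}, the
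outcome is not thin. Next, $g/E\ge2\Omega$, so every $J_i$ equals $\R$ and
$I'=I$. The outcome is therefore not arithmetic.

Changing $\vx^*$ on the columns of $G$ shows that $\cK$ contains $U\vx^*+\vw$
for every $\vw\in\ker G$ with $\|\vw\|_1\le g/\Omega$. By Cramer's rule,
$\ker G$ is spanned by integer vectors of $\ell_1$-norm at most $(r+1)\Psi$.
An integer functional that does not vanish on $\ker G$ thus has width at least
$2g/(\Omega(r+1)\Psi)>W$ on $\cK$. So the outcome is not lift.
\end{proof}

The \emph{critical level} $g_\vt$ is the first of
$\frac18,\frac14,\frac12,1,2,\dots$ at which the test at $\vt$ passes. The
same $\vx^*$ and $\vpi$ are used at all levels. We do not need the outcome to
be monotone in $g$.

%======================================================================
\section{Buffers and almost lossless packing}\label{sec:packing}

\subsection{Buffers and mass}

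The \emph{buffer form}, \emph{buffer radius}, and \emph{mass} of the node are
\[
 \fb=\fq+H^{-2}\fp,\qquad \kappa_j=2(L+1-j),\qquad
 \mu=|Y+\BB_\fb(\kappa_j)| .
\]
Note that $2\le\kappa_j\le3L$. For a target $\vv\in Y$ put
\[
 \fq_\vv=\fq+L^{16}\fq_{\vv,g_\vv},\qquad \fb_\vv=\fq_\vv+H^{-2}\fp .
\]
The test at $(\vv,g_\vv)$ passes Step~1, so \ref{I:q} gives
\begin{equation}\label{eq:bsmall}
 \fq_\vv\preceq(j+1)L^{16}K^{-2}\fp,\qquad
 \|\cdot\|_\fb\le\|\cdot\|_{\fb_\vv}\le\frac{L^9}{K}\|\cdot\|_\fp
 \le\frac{\|\cdot\|_\fp}{11E}.
\end{equation}
In particular, Lemma~\ref{lem:balls} applies to $\fb_\vv$.

We test only a sparse set of targets. Tile $\R^r$ by congruent
$\fp$-orthogonal boxes with side lengths in $(\frac12,1]$. Choose one
\emph{representative} of $Y$ in each box that meets $Y$, and let $Y_0$ be the
set of representatives. The sets $\vt+\BB_\fp(1)$ with $\vt\in Y_0$ lie in
$Y+\BB_\fb(\kappa_j)$ and cover each point at most $5^r$ times. By
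Lemma~\ref{lem:balls}(b),
\begin{equation}\label{eq:reps}
 |Y_0|\,\Psi\le(5L)^r\mu .
\end{equation}

\subsection{Region growing}

Compute $g_\vt$ for all $\vt\in Y_0$. While some representative is unassigned,
choose an unassigned $\vv$ with the largest critical level as the next
\emph{anchor}. Let $C^{(k)}$ be the set of unassigned representatives $\vt$
with $\|\vt-\vv\|_{\fb_\vv}\le kL^4$, and let
$M_k=|C^{(k)}+\BB_{\fb_\vv}(\kappa_j)|$. Take the least $k\ge0$ with
$M_{k+1}\le(1+1/L)M_k$. Assign the set $C_\vv=C^{(k+1)}$ to $\vv$, and put
$\mu_\vv=M_{k+1}$. The \emph{cluster} $Y_\vv$ consists of the targets whose
representatives lie in $C_\vv$. The clusters partition $Y$.

\begin{lemma}[Packing]\label{lem:packing}
The chosen index satisfies $k<L^3$, and
\begin{enumerate}[label=\textup{(\alph*)}]
\item $Y_\vv\subseteq C_\vv+\BB_{\fb_\vv}(1)$ and
$C_\vv+\BB_{\fb_\vv}(\kappa_j)\subseteq\vv+\BB_{\fb_\vv}(2L^7)
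\subseteq\vv+\frac18Q(\vv,g_\vv)$;
\item $\Psi(\fb_\vv)\le L^r\mu_\vv$;
\item $\sum_\vv\mu_\vv\le(1+1/L)\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:balls}(b) gives $M_0\ge L^{-r}\Psi(\fb_\vv)$, which proves (b).
It also gives $M_{L^3}\le(6L^7)^r\Psi(\fb_\vv)$. Hence
$M_{L^3}/M_0\le L^{9L}<2^{L^2}\le(1+1/L)^{L^3}$, and so $k<L^3$. A box has
$\fp$-diameter at most $\sqrt r\le11E$, so \eqref{eq:bsmall} gives the first
inclusion in (a). The other two follow from $(k+1)L^4+\kappa_j\le2L^7$ and
$\|\cdot\|_{\fb_\vv}\ge L^8\|\cdot\|_{\vv,g_\vv}$.

For (c), call $C^{(k)}+\BB_{\fb_\vv}(\kappa_j)$ the \emph{inner set} of $\vv$.
It lies in $Y+\BB_\fb(\kappa_j)$ and has at least $\mu_\vv/(1+1/L)$ points. It
suffices to show that the inner sets are disjoint. Suppose that
$\vs=\vt+\vw=\vt'+\vw'$ lies in the inner sets of $\vv$ and of a later anchor
$\vv'$. Here $\vt$ and $\vt'$ are representatives, and $\vw$ and $\vw'$ lie in
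the respective balls. We have $g_{\vv'}\le g_\vv$. By (a) and
Lemma~\ref{lem:compare},
\[
 Q(\vv',g_{\vv'})\subseteq4Q(\vs,g_{\vv'})\subseteq4Q(\vs,g_\vv)
 \subseteq16Q(\vv,g_\vv).
\]
With \eqref{eq:round} this gives
$\|\cdot\|_{\fb_\vv}\le16L^2\|\cdot\|_{\fb_{\vv'}}$. Hence
$\|\vt'-\vv\|_{\fb_\vv}\le kL^4+3L+48L^3\le(k+1)L^4$. But then $\vt'$ would
have been assigned to $\vv$, a contradiction.
\end{proof}

\subsection{What an anchor learns}

Let $\vx^*$, $\vpi$, and $\bar F$ now refer to the anchor $\vv$. Define a new
reference by
\[
 y_i'=\frac{\fq(\va_i)\,y_i+L^{16}\fq_{\vv,g_\vv}(\va_i)\,x_i^*}{\fq_\vv(\va_i)} .
\]

\begin{lemma}[Updated reference]\label{lem:learn}
If the node is faithful and $A\vz\in Y_\vv$, then $\bar F(\vz)\le5g_\vv$ and
$\sum_{i\in I}|z_i-y_i'|\,\|\va_i\|_{\fq_\vv}\le(j+1)L^{12}$.
\end{lemma}

\begin{proof}
The first claim follows from Lemmas~\ref{lem:packing}(a) and~\ref{lem:pass},
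because $\vz$ is optimal for its target. Apply Lemma~\ref{lem:deviation} with
$\ff=L^{16}\fq_{\vv,g_\vv}$ and $C=L^{10}$. It gives
$\sum_i|z_i-x_i^*|\,\|\va_i\|_\ff\le7rL^{10}\le L^{12}$. Since
$\fq_\vv=\fq+\ff$,
\[
 |z_i-y_i'|\,\|\va_i\|_{\fq_\vv}
 \le\frac{\fq(\va_i)|z_i-y_i|+\ff(\va_i)|z_i-x_i^*|}{\|\va_i\|_{\fq_\vv}}
 \le|z_i-y_i|\,\|\va_i\|_\fq+|z_i-x_i^*|\,\|\va_i\|_\ff .
\]
Sum over $i$ and use \eqref{eq:faithful}.
\end{proof}

An anchor with $g_\vv=\frac18$ is \emph{solved}. Costs of integer vectors are
integers and $5g_\vv<1$. So by \eqref{eq:reduced} and Lemma~\ref{lem:pass},
the integer optimum at each $\vt\in Y_\vv$ equals
\begin{equation}\label{eq:leaf}
 \lceil f(\vv)+\vpi(\vt-\vv)\rceil ,
\end{equation}
and Lemma~\ref{lem:pass} constructs a vector attaining it.

%======================================================================
\section{Thin, arithmetic, and lift children}\label{sec:children}

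Let $\vv$ be an unsolved anchor. The test at $(\vv,g_\vv/2)$ did not pass, and
its outcome determines one child. In each case we specify a removed set
$X\subseteq I$, a vector $\ve\in\Z^X$, a symmetric window $\cD\subseteq\Z^r$,
and a form $\fp'$. We put
\[
 Y^{\rm res}=Y_\vv-A_X\ve+\cD .
\]

\paragraph{Thin child.}
Choose real coordinates in which $\fp=\sum_l\xi_l^2$ and
$\fq_\vv=\sum_l\sigma_l^2\xi_l^2$, with $\sigma_1\ge\dots\ge\sigma_r>0$. Let
$m_k$ be the number of indices $l$ with $\sigma_l>1/(KR^{3k})$. By the thin
outcome, \eqref{eq:round}, and \eqref{eq:dilate}, some $\vw$ has
$\|\vw\|_{\vv,g_\vv}>\|\vw\|_\fp/(2L^2K)$. Since
$\|\cdot\|_{\fq_\vv}\ge L^8\|\cdot\|_{\vv,g_\vv}$, we get $m_0\ge1$. All $m_k$
are at most $L$, so there is $k\le\log L$ with
\begin{equation}\label{eq:gap}
 m_{k+1}\le2m_k .
\end{equation}
Put $m=m_k\ge1$ and $h=KR^{3k+2}$, so that $hR\le H$. Let
$X=\{i:\|\va_i\|_{\fq_\vv}>1/h\}$, let $e_i$ be an integer nearest to $y_i'$,
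and let
\[
 \cD=\BB_{\fq_\vv}(2L^{13})\cap\BB_\fp(2L^{13}h),\qquad
 \fp'=\fp+\frac{h^2}{2L}\,\fq_\vv .
\]

\paragraph{Arithmetic child.}
Take $X$ and $\ve$ from Step~2 of the failed test. Let $\cD=\BB_{\fb_\vv}(1)$
and $\fp'=\fp$.

\paragraph{Lift child.}
Take $X$, $\ve$, and $\cD$ as for an arithmetic child, and take $\vbeta$ and
$\lambda_0$ from Lemma~\ref{lem:fail}. Replace each remaining column by
$(\va_i,\vpsi\vu_i)\in\Z^{r+1}$, and put
\[
 \fp'(\vw,\omega)=\fp(\vw)+Z^2(\omega-\vbeta\vw)^2 .
\]
The other forms are extended by ignoring $\omega$.

\medskip
In all three cases the child has depth $j+1$, pool $I\setminus X$, forms
$\fp'$ and $\fq_\vv$, and reference $\vy'$. Its lattice $\Lambda'$ is
generated by its columns, and is identified with a standard lattice by a
choice of basis. The \emph{candidate} targets of a thin or arithmetic child
are the points of $Y^{\rm res}$. Those of a lift child are the integer points
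$(\vw,\omega)$ with $\vw\in Y^{\rm res}$ and
$|\omega-\vbeta\vw-\lambda_0|\le L^{28}$. The child keeps the candidates that
lie in $\Lambda'$ and have $\fp'$-norm at most $\Omega$. If none remains, the
child is not created. We write $r'$, $\Psi'$, and $\mu'$ for its rank,
normalized volume, and mass.

\begin{lemma}[Progress]\label{lem:progress}
The child satisfies \ref{I:cols}--\ref{I:q} and has $\Psi'\le\Psi$. A lift
child has $r'=r+1$ and $\Psi'\le\Psi/Z$. The other children have $r'\le r$,
and for a thin child
\begin{equation}\label{eq:thinprogress}
 m\le r-r'+\frac{\log(\Psi/\Psi')}{\log R}.
\end{equation}
\end{lemma}

\begin{proof}
Invariant \ref{I:cols} holds by construction. On each remaining column, $\fp'$
exceeds $\fp$ by at most $1/(2L)$, by the choice of $X$ or by
\eqref{eq:thickness}. This gives \ref{I:norm}. Invariant \ref{I:q} follows
from \eqref{eq:bsmall} and $\fp\preceq\fp'$.

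For an arithmetic child, $\Lambda'$ is a proper sublattice. By
Lemma~\ref{lem:balls}(d), $\Psi'\le\Psi$, and either $r'<r$ or
$\Psi'\le\Psi/2$.

For a thin child, restricting $\fp$ to $\Lambda'$ does not increase $\Psi$. By
eigenvalue interlacing, at least $m-(r-r')$ of the numbers $\sigma_l$ of the
restricted forms exceed $1/(KR^{3k})=R^2/h$. When we pass from $\fp$ to
$\fp'$, each of them divides the normalized volume by
$(1+h^2\sigma_l^2/(2L))^{1/2}\ge R$. This proves \eqref{eq:thinprogress}.

For a lift child, $\vpsi$ does not vanish on $\ker G$, so the lifted columns
of $G$ already have rank $r+1$. As $\Lambda'\subseteq\Z^{r+1}$ and
$\det\fp'=Z^2\det\fp$ on $\Z^{r+1}$, we get $\Psi'\le\Psi/Z$.

In every case $r+\log\Psi$ drops by at least one, and $r+\log\Psi/\log Z$ does
not increase. This gives \ref{I:pot}.
\end{proof}

\begin{lemma}[Completeness]\label{lem:complete}
We have $\cD\subseteq\BB_{\fb_\vv}(L^{14})$. If the node is faithful and
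$A\vz\in Y_\vv$, then the child is created and is faithful, and
\begin{equation}\label{eq:window}
 \sum_{i\in X}|z_i-e_i|\le H,\qquad
 \sum_{i\in X'}(z_i-e_i)\va_i\in\cD\quad\text{for all }X'\subseteq X .
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from $2L^{13}h\le hR\le H$. For a thin child, $z_i$ is
an integer, so $|z_i-e_i|\le2|z_i-y_i'|$. Lemma~\ref{lem:learn} gives
$\sum_{i\in X}|z_i-e_i|\,\|\va_i\|_{\fq_\vv}\le2L^{13}$. By the choice of $X$
it follows that $\sum_{i\in X}|z_i-e_i|\le2L^{13}h$. These two bounds imply
\eqref{eq:window}.

For the other children put $g=g_\vv/2$. Lemma~\ref{lem:learn} gives
$\bar F(\vz)\le10g$. Lemma~\ref{lem:packing}(a) and \eqref{eq:dilate} give
$A\vz\in\vv+\frac14Q(\vv,g)$. So $\vz$ is relevant in the sense of
Lemma~\ref{lem:fail}, and $\sum_{i\in X}|z_i-e_i|\le11E$. Now
\eqref{eq:bsmall} gives \eqref{eq:window}.

By \eqref{eq:window}, $A_{I\setminus X}\vz\in Y^{\rm res}$. Together with
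\eqref{eq:strip} in the lift case, this shows that the target of $\vz$ in the
child is a candidate. It is kept because $\|\vz\|_1\le\Omega$. The second
condition in \eqref{eq:faithful} follows from Lemma~\ref{lem:learn}.
\end{proof}

\begin{lemma}[Mass]\label{lem:mass}
We have $\mu'\le\chi\mu_\vv$, where $\chi=L^{30m}$ for a thin child, $\chi=1$
for an arithmetic child, and $\chi=L^2H/Z$ for a lift child.
\end{lemma}

\begin{proof}
Suppose that $\cD$ is covered by $\chi_0$ integer translates of
$\BB_{\fb_\vv}(1)$. The buffer form of the child dominates $\fb_\vv$, and its
buffer radius is $\kappa_j-2$. By Lemma~\ref{lem:packing}(a), the set counted
by $\mu'$, with any new coordinate deleted, lies in
\[
 C_\vv+\BB_{\fb_\vv}(1)-A_X\ve+\cD+\BB_{\fb_\vv}(\kappa_j-2).
\]
This set is covered by $\chi_0$ translates of
$C_\vv+\BB_{\fb_\vv}(\kappa_j)$, so it has at most $\chi_0\mu_\vv$ points.

For arithmetic and lift children, $\chi_0=1$. A buffered point $(\vw,\omega)$
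of a lift child satisfies $|\omega-\vbeta\vw-\lambda_0|\le L^{28}+3LH/Z$. So
at most $L^2H/Z$ such points lie over each $\vw$.

For a thin child, classify the points $\vw\in\cD$ by the integers
$\lfloor L\sigma_l\xi_l(\vw)\rfloor$ for $l\le m_{k+1}$. Each of these takes
at most $4L^{14}+1\le L^{15}$ values. By \eqref{eq:gap} there are at most
$L^{30m}$ classes. Let $\vw$ be the difference of two points of one class.
Then $\|\vw\|_\fp\le4L^{13}h$. Since $\sigma_l\le1/(hR)$ for $l>m_{k+1}$, and
$H\ge hR\ge hL^{14}$,
\[
 \fb_\vv(\vw)\le\frac{m_{k+1}}{L^2}
 +\Bigl(\frac{4L^{13}h}{hR}\Bigr)^2+\Bigl(\frac{4L^{13}h}{H}\Bigr)^2
 \le\frac1L+\frac{32}{L^2}\le1 .
\]
Each class therefore lies in one translate of $\BB_{\fb_\vv}(1)$.
\end{proof}

%======================================================================
\section{Implementation: oracles and transfers}\label{sec:impl}

\subsection{Oracles and bit lengths}

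\begin{lemma}[Cost of a test]\label{lem:oracle}
If the data of a node are short, then one test, or one construction in
Lemma~\ref{lem:pass}, takes time $O^*(\Psi)$ and has short output.
\end{lemma}

\begin{proof}
Consider the polyhedra
\[
 \{(A\vx,\eta):\vx\in\R^I,\ \eta\ge F(\vx)\}\qquad\text{and}\qquad
 \{(U\vx,\eta):\vx\in\cX,\ \eta\ge F(\vx)\}.
\]
They are pointed, have dimension at most $L^2+1$, and have short integer
vertices and rays. Linear optimization over them separates by type, so $|I|$
binary searches give an optimal point together with a preimage $\vx$. The sets
$Q$, $\cC$, and $\cK$ arise from at most two copies of these polyhedra and a
box, by imposing explicit linear constraints and projecting. Hence \ref{P:gls}
computes all required optima, multipliers, preimages, and ellipsoids in time
$O^*(|I|)$. This is $O^*(\Psi)$ by \eqref{eq:nodefacts}.

Step~2 makes $O^*(1)$ calls to Lemma~\ref{lem:span}. Step~3 takes time
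$O^*(2^D)$, which is $O^*(\Psi)$ by the same lemma.

In Lemma~\ref{lem:pass} it suffices to reduce the number of fractional
coordinates to $D$ without increasing the cost. Scan the coordinates. Whenever
$D+1$ scanned coordinates are fractional, replace them by an optimal vertex of
the linear program on those coordinates. Its right-hand side depends only on
$U\vx'$, on integer coordinates, and on unscanned coordinates, which share a
short denominator. So the numbers stay short.
\end{proof}

\paragraph{Bit lengths.}
At each node, choose the lattice basis so that some $r$ independent columns
are in Hermite normal form. Their entries are then at most $\Psi$. By Cramer's
rule and Lemma~\ref{lem:balls}(a), every vector $\vw$ has coordinates of
absolute value at most $r\Psi^2\|\vw\|_\fp$. Thus columns and targets have
$O(L+\log\Omega)$ bits at every depth.

The form $\fp$ enters a test only through the comparison in Step~1. Therefore
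$\vx^*$, $\vpi$, $\fq_{\vt,g}$, $\vpsi$, $\vbeta$, $\lambda_0$, and the change
of basis to a child are short, with a bound independent of the depth. The
forms $\fp$ and $\fq$ are linear combinations, with short coefficients, of
$O(L)$ forms built from such data and pulled back through at most $L$ changes
of basis. Each $y_i$ is a weighted mean of at most $L$ values $x_i^*$, with
weights given by these forms. So all stored numbers are short. The counts
$m_k$ are read off from the inertia of the rational forms
$\fq_\vv-(KR^{3k})^{-2}\fp$; the numbers $\sigma_l$ are never computed.

\subsection{Exact transfers}

\begin{lemma}[Removed types]\label{lem:transfer}
For an unsolved anchor one can compute, in time $O^*(\mu_\vv^\rho)$, a table
$T_X$ on $\cD$ with the following properties. Each finite entry $T_X(\vw)$
equals $F_X(\vx)$ for some $\vx\in\Z^X$ with $A_X(\vx-\ve)=\vw$. If
\eqref{eq:window} holds, then $T_X(A_X(\vz-\ve))\le F_X(\vz)$.
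\end{lemma}

\begin{proof}
Number the types of $X$ consecutively. By \eqref{eq:nodefacts},
$|X|\le2^{3L}$. For each of the first $3LH^2+1$ primes, split $X$ into buckets
by residue. Each bucket gets a table on $\cD$, which considers the assignments
to the bucket that differ from $\ve$ in at most one type and by at most $H$.
At each displacement it stores the least total cost of such an assignment.
Convolve the bucket tables one after another, restricting to $\cD$ after each
step. Let $T_X$ be the entrywise minimum over the primes.

The buckets are disjoint, so every finite entry is attained. Under
\eqref{eq:window}, $\vz$ differs from $\ve$ on at most $H$ types. The product
of the pairwise differences of their indices has at most $3LH^2$ prime
factors, so one of our primes puts them in distinct buckets. For that prime
all partial sums of the displacement of $\vz$ lie in $\cD$, which gives the
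inequality.

There are $O^*(1)$ convolutions. By Lemmas~\ref{lem:balls}(c)
and~\ref{lem:packing}(b), each has length at most
$(12L^{14})^rL^r\mu_\vv=O^*(\mu_\vv)$. Building the bucket tables is no more
expensive, since $|X|\le|\BB_{\fb_\vv}(1)|\le\mu_\vv$.
\end{proof}

%======================================================================
\section{The recursion, the total mass, and the running time}\label{sec:recursion}

\subsection{One node}

Each node returns a table $T$ on $Y$. A node of rank zero has an empty pool
and returns $T(\vzero)=0$. Any other node proceeds as follows.
\begin{enumerate}
\item Choose the representatives, compute their critical levels, and form the
clusters.
\item For a solved anchor, fill in $T$ on $Y_\vv$ by \eqref{eq:leaf}.
\item For an unsolved anchor, build the child and compute its table $T'$
recursively. For a lift child, minimize over the new coordinate. Missing
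entries are $+\infty$. For $\vt\in Y_\vv$ set
\begin{equation}\label{eq:combine}
 T(\vt)=\min_{\vw\in\cD}\bigl\{T_X(\vw)+T'(\vt-A_X\ve-\vw)\bigr\}.
\end{equation}
\end{enumerate}

\begin{lemma}[Local work]\label{lem:local}
Apart from recursive calls, a node of mass $\mu$ takes time $O^*(\mu^\rho)$.
The work outside $(\min,+)$-convolutions takes time $O^*(\mu)$, and the total
length of these convolutions is $O^*(\mu)$.
\end{lemma}

\begin{proof}
We have $|Y|\le\mu$. By Lemma~\ref{lem:high}, each representative needs
$O^*(1)$ tests. By Lemma~\ref{lem:oracle} and \eqref{eq:reps}, all tests take
time $O^*(\mu)$. The same bound covers the pools, forms, and references of the
children.

The remaining work for an anchor consists of $O^*(1)$ enumerations, sumsets,
and convolutions of sets contained in translates of $\BB_{\fb_\vv}(2L^{14})$.
In the lift case we also list $O(L^{28})$ values of the new coordinate per
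point. By Lemmas~\ref{lem:balls} and~\ref{lem:packing}(b), each of these
operations has size $O^*(\mu_\vv)$. Sumsets, including those that define
$M_k$, take near-linear time by the fast Fourier transform. Now sum over the
anchors with Lemma~\ref{lem:packing}(c).
\end{proof}

\subsection{The total mass}

\begin{proposition}[Total mass]\label{prop:mass}
The masses of all nodes sum to at most $\Xi^{O(1)}N^d$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:balls}(b), the root has mass
$\mu_0\le|\BB_\fp(3LH)|\le(9LH)^d(2dN)^d=\Xi^{O(1)}N^d$.

For a node, let $\Pi$ be the product of the factors $\chi$ of
Lemma~\ref{lem:mass} along its path from the root. On this path $\Psi$ never
increases and stays in $[1,2^L]$. By Lemma~\ref{lem:progress}, the number of
lifts is therefore at most $L/\log Z=L/(s^2\log^2L)$. Each contributes
$\log(L^2H/Z)=O(s\log^2L)$ to $\log\Pi$, for a total of $O(L/s)$.

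The total decrease of the rank is at most $d$ plus the number of lifts. By
\eqref{eq:thinprogress}, the numbers $m$ of the thin steps sum to at most
$d+L/\log Z+L/\log R$. These steps contribute $30\log L$ times this sum, which
is $O(d\log L+L/s)$. Hence $\Pi\le\Xi^{O(1)}$.

By Lemmas~\ref{lem:packing}(c) and~\ref{lem:mass}, the sum of $\mu/\Pi$ over
the nodes of depth $j$ is at most $(1+1/L)^j\mu_0\le3\mu_0$. There are at most
$L+1$ depths.
\end{proof}

\subsection{Correctness}

\begin{proposition}[Exact tables]\label{prop:correct}
At every node, each finite entry $T(\vt)$ equals $F_I(\vx)$ for some
$\vx\in\Z^I$ with $A_I\vx=\vt$. At a faithful node, $T(A_I\vz)=F_I(\vz)$.
\end{proposition}

\begin{proof}
We use induction from the leaves. Both claims are clear in rank zero, and the
entries \eqref{eq:leaf} are exact. Formula \eqref{eq:combine} joins
assignments to disjoint sets of types, so its finite entries are attained.

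Suppose that the node is faithful and that $A_I\vz$ lies in the cluster of an
unsolved anchor. By Lemma~\ref{lem:complete}, the child is faithful and
\eqref{eq:window} holds. By induction and Lemma~\ref{lem:transfer}, the term
$\vw=A_X(\vz-\ve)$ of \eqref{eq:combine} is at most $F_I(\vz)$. Equality holds
because $\vz$ is optimal for its target.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Preprocess as in Section~\ref{sec:types} and run the recursion. If $T(\vb)$ is
finite at the root, trace it back. One linear scan finds the minimizing pair
in each convolution, and Lemma~\ref{lem:pass} supplies the vector at a solved
anchor. If the resulting vector respects the original intervals, distribute it
over the original variables and output it. In every other case report
infeasibility. This is correct by Lemma~\ref{lem:penalty} and
Proposition~\ref{prop:correct}.

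Since $\sum\mu^\rho\le(\sum\mu)^\rho$, Lemma~\ref{lem:local} and
Proposition~\ref{prop:mass} bound the running time by
$(n+\Xi^CN^{\rho d})\poly(\cB)$ for a constant $C$. Take
$s=\lceil C'/\eps\rceil$ for a large constant $C'$. As
$L=O(d\log(2d)+d\log N)$, definition \eqref{eq:Xi} gives
\[
 C\log\Xi\le\tfrac\eps2\,d\log N+O\bigl(\eps^{-2}d\log^2(2d)\bigr)
 +O\bigl(\eps^{-2}d(\log\log2N)^2\bigr).
\]
If $\log N\ge C''\eps^{-4}$ for a large constant $C''$, the last term is at
most $\frac\eps2d\log N$. Otherwise $\log\log2N=O(\log(2/\eps))$. In both
cases we obtain \eqref{eq:time}.

A randomized convolution algorithm is repeated $\poly(\cB+\log\Xi)$ times per
call, taking the entrywise majority. Then all calls are correct with
probability at least $2/3$.

If $\vc=\vzero$, all table entries are nonnegative, and every restriction of
$\vz$ costs zero. We may therefore replace each positive entry by $+\infty$.
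All convolutions become Boolean and take near-linear time, which gives the
bound with $\rho=1$.
\end{proof}

\begin{remark}[The remaining logarithm]
To find the gap \eqref{eq:gap} we allow $\log L+1$ thresholds, separated by
powers of $L$. Even for constant $s$ this makes $H=L^{\Theta(\log L)}$, and
the root mass contains the factor $H^d$. This is the source of the second
logarithm in $d\log^2d$. Whether \eqref{eq:main} can be solved in time
$(dN)^{O(d)}$ times a polynomial remains open. Theorem~\ref{thm:main} gives
this bound when $\log N=\Omega(\log^2d)$.
\end{remark}

\end{document}
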